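\documentclass[11pt,a4paper]{article}
\usepackage[a4paper,total={6in,8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}

\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\SO}{\textup{SO}}
\newcommand{\SU}{\textup{SU}}
\newcommand{\Sp}{\textup{Sp}}
\newcommand{\Spin}{\textup{Spin}}
\newcommand{\Un}{\textup{U}}
\newcommand{\eps}{\varepsilon}
\newcommand{\inner}[2]{\langle #1,#2\rangle}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{A Sharp Gowers Trick for Compact Lie Groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
For a subset $A$ of a compact group, let $\lambda(A)$ be the norm of averaging over $A$ on the mean-zero functions in $L^2$. The Gowers trick bounds $\lambda(A)$ in terms of the measure $\alpha$ of $A$. For groups such as $\SO(n)$ and $\SU(n)$, Ellis, Kindler, Lifshitz and Minzer found the right order of magnitude when $n$ is large and $\alpha\ge \exp(-c\sqrt n)$.

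In this paper we solve the extremal problem exactly. For every $n\ge 3$ with $n\neq 4$, and every $\alpha\in(0,1)$, the subsets of $\SO(n)$ of measure $\alpha$ that maximise $\lambda$ are precisely the caps $\{g:\inner{u}{gv}>t\}$. The same holds in $\SU(n)$, for large $n$, down to measure $2^{-(2-o(1))n^2}$, and it fails below $2^{-2n^2}$.

Both results come from a comparison theorem for arbitrary compact Lie groups: if all non-zero orbits in an orthogonal representation have dimension at least $k$, then each matrix coefficient of a pair of unit vectors is dominated, in the convex order, by a coordinate of a random point of the sphere $S^k$. The theorem also gives a concentration inequality that is uniform over all representations, and the best constant in an $L^2\times L^2\to L^p$ convolution inequality on $\SO(n)$ for every $p$.
\end{abstract}

\section{Introduction}

Let $G$ be a compact group with Haar probability measure $\mu$, and let $A\subseteq G$ be a measurable set of measure $\alpha>0$. Averaging over $A$ defines an operator $T_Af(x)=\E_{a\sim A}[f(ax)]$, and we write $\lambda(A)$ for its norm on the mean-zero functions in $L^2(G)$. The smaller $\lambda(A)$ is, the better multiplication by $A$ mixes the group. An argument of Gowers \cite{gowers}, which has its roots in work of Sarnak and Xue \cite{sx} and is now called the \emph{Gowers trick}, shows that
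\begin{equation}\label{eq:gowers}
\lambda(A)\le (\alpha D)^{-1/2},
\end{equation}
where $D$ is the least dimension of a nontrivial complex representation of $G$. Gowers used this to show that finite groups need not contain large product-free sets. He also asked whether product-free subsets of $\SU(n)$ are exponentially small, the natural example being $\{g:\operatorname{Re}g_{11}<-1/2\}$. Here \eqref{eq:gowers} is of little help, since it is empty as soon as $\alpha\le 1/n$.

Ellis, Kindler, Lifshitz and Minzer \cite{eklm} got past this barrier by developing a theory of hypercontractivity on compact Lie groups. They bounded the measure of a product-free subset of $\SU(n)$ by $\exp(-cn^{1/3})$. At the centre of their proof is a stronger form of the Gowers trick \cite[Theorem 1.9]{eklm}: for large $n$, a symmetric subset of $\SO(n)$, $\SU(n)$ or $\Sp(n)$ satisfies
\begin{equation}\label{eq:eklm}
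\lambda(A)\le \sqrt{\frac{C\log(1/\alpha)}{n}}\qquad\text{provided }\alpha\ge e^{-c\sqrt n}.
\end{equation}

We determine how large $\lambda(A)$ can be, and which sets are extremal. For a real number $k\ge1$, let $\xi_k$ be a random variable on $[-1,1]$ whose density $\rho_k(x)$ is proportional to $(1-x^2)^{k/2-1}$. When $k$ is an integer, this is a coordinate of a uniformly random point of $S^k\subset\R^{k+1}$. For $0<\alpha<1$ define $t_k(\alpha)$ and $\lambda_k(\alpha)$ by
\[
\Pr[\xi_k>t_k(\alpha)]=\alpha,\qquad \lambda_k(\alpha)=\E[\xi_k\mid \xi_k>t_k(\alpha)].
\]
Thus $\lambda_k(\alpha)$ is the height of the centre of mass of a spherical cap of measure $\alpha$. By a \emph{cap} in $\SO(n)$ or $\SU(n)$ we mean a set $\{g:\operatorname{Re}\inner{u}{gv}>t\}$, where $u,v$ are unit vectors in $\R^n$ or $\CC^n$ respectively.

\begin{theorem}\label{thm:so}
Let $n\ge3$ with $n\ne4$, and let $A\subseteq\SO(n)$ have measure $\alpha\in(0,1)$. Then
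\[\lambda(A)\le\lambda_{n-1}(\alpha),\]
with equality if and only if $A$ differs from a cap by a null set.
\end{theorem}

For $\SO(3)$ the bound is simply $\lambda(A)\le 1-\alpha$. The group $\SO(4)$ is a true exception, because it maps onto $\SO(3)$; the maximum there is again $1-\alpha$, by Corollary \ref{cor:gap} below. In $\SU(n)$ the answer changes at a very small measure.

\begin{theorem}\label{thm:su}
For every $\eps\in(0,1)$ there exists $n_0$ such that the following holds for all $n\ge n_0$. If $A\subseteq\SU(n)$ has measure $\alpha$, where $2^{-(2-\eps)n^2}\le\alpha\le1/2$, then
\[\lambda(A)\le\lambda_{2n-1}(\alpha),\]
with equality if and only if $A$ differs from a cap by a null set. For every $\alpha\le 2^{-2n^2}$, some set of measure $\alpha$ violates this inequality.
\end{theorem}

Sets of measure greater than $1/2$ are covered by passing to the complement, which leaves $\alpha\lambda(A)$ unchanged.

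\subsection{Quasirandomness and matrix coefficients}

Let $V$ be an orthogonal representation of $G$. We reserve the term \emph{matrix coefficient} for a function $F(g)=\inner{u}{gv}$ in which $u,v\in V$ are unit vectors. To bound $\lambda(A)$ is to bound the average of such a function over $A$. The Gowers trick does this using only the second moment of $F$, which is given by the Schur orthogonality relations. Our main theorem controls every convex function of $F$.

\begin{theorem}\label{thm:main}
Let $G$ be a compact Lie group, let $k\ge1$, and let $V$ be an orthogonal representation of $G$ in which the stabiliser of every non-zero vector has codimension at least $k$. Then for all unit vectors $u,v\in V$ and all continuous convex functions $\Phi\colon[-1,1]\to\R$,
\[
\int_G\Phi(\inner{u}{gv})\,d\mu(g)\le \E\,\Phi(\xi_k).
\]
\end{theorem}

The representation may be reducible or infinite-dimensional. For a nontrivial compact connected Lie group $G$, let $m(G)\ge1$ be the least codimension of a proper closed subgroup. Theorem \ref{thm:main} applies with $k=m(G)$ to \emph{every} representation without non-zero invariant vectors. We have $m(\SO(n))=n-1$ and $m(\SU(n))=2n-2$ for $n\neq4$, and $m(\Sp(n))=4n-4$ for $n\ge2$; see \cite{mann}. The same parameter governs the doubling of very small sets, by work of Jing, Tran and Zhang \cite{jtz} and of Machado \cite{machado}.

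Equality holds for all $\Phi$ when $G$ acts transitively on the unit sphere of $V=\R^{k+1}$. So the theorem with $k=m(G)$ is exact for $\SO(n)$, for $\Spin(n)$, for $G_2$, and for every connected group with a circle quotient. In Section \ref{sec:apps} we check that for no connected group can $m(G)$ be replaced by a larger number.

One may view Theorem \ref{thm:main} as a compact counterpart of the uniform decay estimates for matrix coefficients of non-compact semisimple groups, such as that of Cowling, Haagerup and Howe \cite{chh}. On a compact group there is no decay at infinity, and the uniform statement concerns the distribution of the coefficient instead. Bounds in the opposite direction, namely lower bounds on the moments in terms of $\dim V$, were given by Barvinok \cite{barvinok}.

\subsection{Ideas and techniques}

The usual concentration inequalities on $G$ do not give Theorem \ref{thm:main}, since the Lipschitz constant of a matrix coefficient can be arbitrarily large. In \cite{eklm} this is overcome by treating low degrees through hypercontractivity and high degrees through dimension bounds. Our proof treats all representations in the same way, and it is short.

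\subsubsection*{The metric of the orbit}
We measure derivatives in the metric that the orbit $Gv$ inherits from $V$. In this metric, Bessel's inequality gives $|\nabla F|^2\le 1-F^2$, whatever the representation. If the orbit were an $N$-dimensional minimal submanifold of the unit sphere, then we would also have $\Delta F=-NF$. These two relations lead to a comparison with $S^N$, as in the work of Cheng, Li and Yau \cite{cly} on minimal submanifolds. However, orbits are usually far from minimal, and $\Delta F$ contains a mean curvature term over which we have no control.

\subsubsection*{Removing the mean curvature}
The main new step is to choose the vectors extremally. If $v$ maximises the average of $\inner{u}{gv}$ over a set $A$, then $\int_Ag^{-1}u\,d\mu$ is parallel to $v$. The mean curvature of the orbit inside the sphere is orthogonal to $v$, so the uncontrolled term integrates to zero over $A$.

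\subsubsection*{Comparison at a single level}
This gives information about just one superlevel set of $F$, and the extremal vectors may change with the level. We therefore maximise the excess over the spherical model in the vectors and the level simultaneously, and argue at the point of contact. The device is modelled on the treatment of isoperimetric profiles by Bavard and Pansu \cite{bp}. Differential inequalities for the distribution function of a matrix coefficient also underlie the theorems of Nicola and Tilli \cite{nt} and of Kulikov \cite{kulikov}. In those works one of the vectors is a coherent state, and the inequality comes from holomorphy and isoperimetry, neither of which is used here.

\subsection{Applications}

Throughout this subsection $G$ is a nontrivial compact connected Lie group, and $m=m(G)$.

\subsubsection*{Spectral gaps and product mixing}
We obtain \eqref{eq:eklm} with an explicit constant, and with no restriction on the rank, the measure or the symmetry of the set.

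\begin{corollary}\label{cor:gap}
If $A,B,C\subseteq G$ have measures $\alpha,\beta,\gamma\in(0,1)$, then
\[
\lambda(A)\le\lambda_m(\alpha)\le\sqrt{1-\alpha^{2/m}}\le\sqrt{\frac{2\log(1/\alpha)}{m}},
\]
and for independent $a\sim A$ and $b\sim B$,
\[
\bigl|\Pr[ab\in C]-\gamma\bigr|\le\lambda_m(\alpha)\sqrt{\gamma(1-\gamma)(1-\beta)/\beta}.
\]
\end{corollary}

For a torus, $m=1$ and we recover the classical bound $\sin(\pi\alpha)/(\pi\alpha)$ on the nontrivial Fourier coefficients of $1_A/\alpha$; see \cite{gksw} for a recent use of such bounds.

\subsubsection*{Concentration in all representations}
\begin{corollary}\label{cor:tail}
Let $F$ be a matrix coefficient of a representation of $G$ without non-zero invariant vectors. Then $\mu(F\ge t)\le(1-t^2)^{m/2}$ for all $0\le t\le1$.
\end{corollary}

\subsubsection*{The large spectrum}
A representation in which $A$ fails to mix must come from a homogeneous space of small dimension.

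\begin{corollary}\label{cor:spectrum}
Let $A\subseteq G$ have measure $\alpha\in(0,1)$, and let $V$ be a nontrivial irreducible orthogonal representation on which $\E_{a\sim A}[a]$ has norm at least $\eta\in(0,1)$. Then some non-zero vector of $V$ is fixed by a closed subgroup of codimension at most
\[
\frac{2\log(1/\alpha)}{\log(1/(1-\eta^2))}.
\]
\end{corollary}

\subsubsection*{$L^p$-norms of convolutions}
\begin{corollary}\label{cor:young}
If $f,h\in L^2(G)$ are real-valued and have mean zero, then for all $1\le p<\infty$,
\[
\|f*h\|_p\le \bigl(\E|\xi_m|^p\bigr)^{1/p}\,\|f\|_2\|h\|_2 .
\]
For $G=\SO(n)$ with $n\ge3$, the constant is best possible for every $p$.
\end{corollary}

\subsubsection*{Product-free sets from representations}
Gowers' example makes sense in any representation without invariant vectors. For a unit vector $v$, the set $\{g:\inner{v}{gv}<-1/2\}$ is product-free, since if it contained $g$, $h$ and $gh$ then $\|v+gv+ghv\|^2$ would be negative. By Corollary \ref{cor:tail} its measure is at most $(3/4)^{m/2}$. In $\SU(n)$, therefore, no choice of representation improves on Gowers' example by more than a factor of $O(\sqrt n)$.

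For general product-free sets our method falls short. It solves the spectral problem exactly, but it does not determine the largest product-free set, and we do not improve the upper bound of \cite{eklm} for that problem.

\section{Preliminaries: subgroups, representations and spheres}

Representations are continuous, and act by orthogonal maps on real Hilbert spaces unless we say otherwise. We use the following two standard facts.

\begin{fact}\label{fact:subgroups}
\begin{enumerate}
\item For $n\ge3$ with $n\ne4$, we have $m(\SO(n))=n-1$.
\item For $n\ge6$, the identity component of a proper closed subgroup of $\SU(n)$ of codimension at most $2n-1$ is conjugate to $K=\SU(n-1)$, of codimension $2n-1$, or to $K^+=\textup{S}(\Un(1)\times\Un(n-1))$, of codimension $2n-2$.
\end{enumerate}
\end{fact}

The first item is due to Montgomery and Samelson \cite{ms}. For the second, a proper closed connected subgroup that is irreducible on $\CC^n$ has dimension at most $n(n+1)/2$ by Dynkin's classification \cite{dynkin}, so its codimension is at least $2n$. A subgroup preserving an $r$-dimensional subspace has codimension at least $2r(n-r)$, which forces $r\in\{1,n-1\}$. Finally, a subalgebra of codimension one in a compact Lie algebra contains the commutator subalgebra.

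\begin{fact}\label{fact:pw}
Let $G$ be a nontrivial compact group.
\begin{enumerate}
\item If $\mu(A)>0$, then $\lambda(A)$ is the maximum of $\E_{g\sim A}[F(g)]$ over the matrix coefficients $F$ of the nontrivial irreducible representations of $G$.
\item A matrix coefficient $F$ of an irreducible representation $V$ satisfies $\int F^2\,d\mu=1/\dim V$.
\end{enumerate}
\end{fact}

The first item follows from the Peter--Weyl theorem and the compactness of $T_A$. The second holds because $\int gv\otimes gv\,d\mu$ is a symmetric operator of trace one commuting with $G$.

For a matrix coefficient $F$ and a real number $t$, we put
\[
H_F(t)=\int_G(F-t)_+\,d\mu,\qquad H_k(t)=\E(\xi_k-t)_+ .
\]
These are convex functions of $t$, and $H_k''=\rho_k$ on $(-1,1)$. We write $F\preceq\xi_k$ if $F$ has mean zero and $H_F\le H_k$. A continuous convex function on $[-1,1]$ is a uniform limit of sums of an affine function and positive multiples of functions $(x-t)_+$. Hence $F\preceq\xi_k$ is equivalent to the conclusion of Theorem \ref{thm:main}.

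\begin{lemma}\label{lem:sphere}
Let $k\ge1$.
\begin{enumerate}
\item For $|t|<1$ we have $k\,\E[\xi_k1_{\xi_k>t}]=(1-t^2)\rho_k(t)$.
\item If $F\preceq\xi_k$ and $\mu(A)=\alpha\in(0,1)$, then $\E_{g\sim A}[F(g)]\le\lambda_k(\alpha)$.
\item For $0<\alpha<1$ we have $\lambda_k(\alpha)^2\le1-\alpha^{2/k}$.
\end{enumerate}
\end{lemma}
\begin{proof}
The first item holds because the derivative of $(1-x^2)^{k/2}$ is $-kx(1-x^2)^{k/2-1}$. For the second, take $t=t_k(\alpha)$ and note that
\begin{equation}\label{eq:bathtub}
\int_AF\,d\mu\le H_F(t)+t\alpha\le H_k(t)+t\alpha=\alpha\lambda_k(\alpha).
\end{equation}
For the third, let $s=\lambda_k(\alpha)\in(0,1)$. The substitution $y=(x-s)/(1-sx)$ shows that $\E(1-s\xi_k)^{-k}=(1-s^2)^{-k/2}$. By Jensen's inequality on the event $\xi_k>t_k(\alpha)$, the same expectation is at least $\alpha(1-s^2)^{-k}$. Thus $\alpha\le(1-s^2)^{k/2}$.
\end{proof}

\section{Extremal matrix coefficients}\label{sec:main}

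In this section we prove Theorem \ref{thm:main}. Let $G$ be a compact Lie group with Lie algebra $\mathfrak g$, and let $V\ne0$ be a finite-dimensional representation without non-zero invariant vectors. All matrix coefficients of $V$ have mean zero.

\subsection{Integration by parts along an orbit}

Fix an $\operatorname{Ad}$-invariant inner product on $\mathfrak g$. For a unit vector $v$, let $\mathfrak h$ be the Lie algebra of its stabiliser, let $\mathfrak p=\mathfrak h^\perp$, and let $N=N(v)=\dim\mathfrak p$ be the dimension of the orbit $Gv$. The map $X\mapsto Xv$ is injective on $\mathfrak p$, so we may choose a basis $X_1,\dots,X_N$ of $\mathfrak p$ such that the vectors $X_1v,\dots,X_Nv$ are orthonormal. Put
\[
\Omega(v)=\sum_{i=1}^NX_i^2v .
\]
Two such bases differ by an orthogonal matrix, so $\Omega(v)$ does not depend on the choice. In particular it is fixed by the stabiliser of $v$. Since each $X_i$ acts as a skew-symmetric operator,
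\begin{equation}\label{eq:omega}
\inner{v}{\Omega(v)}=-N(v).
\end{equation}

\begin{lemma}\label{lem:parts}
Let $F(g)=\inner{u}{gv}$, and let $\chi\colon\R\to\R$ be non-decreasing and continuously differentiable. Then
\[
-\int_G\chi(F(g))\,\inner{u}{g\Omega(v)}\,d\mu(g)\le\int_G\chi'(F)\,(1-F^2)\,d\mu .
\]
\end{lemma}
\begin{proof}
Let $D_i\phi(g)=\frac{d}{ds}\phi(g\exp(sX_i))|_{s=0}$. Then $D_iF(g)=\inner{u}{gX_iv}$ and $\sum_iD_i^2F(g)=\inner{u}{g\Omega(v)}$. By the invariance of $\mu$ we may integrate by parts, so the left-hand side equals $\int\chi'(F)\sum_i(D_iF)^2\,d\mu$. The vectors $gv,gX_1v,\dots,gX_Nv$ are orthonormal, and so Bessel's inequality gives $F^2+\sum_i(D_iF)^2\le1$.
\end{proof}

\subsection{The comparison argument}

Fix a real number $k\ge1$, and define the \emph{excess} of $V$ by
\[
e_k(V)=\max\bigl\{H_F(t)-H_k(t):\ F\text{ a matrix coefficient of }V,\ |t|\le1\bigr\}.
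\]
The maximum exists by compactness. At $t=\pm1$ the difference vanishes, so $e_k(V)\ge0$, and if $e_k(V)>0$ then every maximiser has $|t|<1$.

\begin{proposition}\label{prop:key}
Suppose that $e_k(V)$ is attained by $F(g)=\inner{u}{gv}$ at some $t\in(-1,1)$. Then $H_F$ is differentiable at $t$, with $H_F'(t)=H_k'(t)$. Moreover $N(u)\le k$ and $N(v)\le k$, and both inequalities are strict if $e_k(V)>0$.
\end{proposition}
\begin{proof}
Write $e=e_k(V)$. The convex function $H_F$ lies below the smooth function $H_k+e$ and touches it at $t$. It follows that $H_F$ is differentiable at $t$, with the same derivative as $H_k$. In other words $\mu(F=t)=0$, and the set $A=\{F>t\}$ has measure $\alpha:=\Pr[\xi_k>t]$. Writing $M=\E[\xi_k1_{\xi_k>t}]>0$, we obtain
\[
\int_AF\,d\mu=H_F(t)+t\alpha=H_k(t)+t\alpha+e=M+e .
\]

\emph{Varying the vector.} Let $w=\int_Ag^{-1}u\,d\mu(g)$. For any unit vector $v'$, the matrix coefficient $\tilde F(g)=\inner{u}{gv'}$ satisfies
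\[
\inner{w}{v'}=\int_A\tilde F\,d\mu\le H_{\tilde F}(t)+t\alpha\le M+e,
\]
and equality holds for $v'=v$. Hence $w=(M+e)v$. By \eqref{eq:omega},
\begin{equation}\label{eq:lower}
-\int_A\inner{u}{g\Omega(v)}\,d\mu(g)=-\inner{w}{\Omega(v)}=N(v)(M+e).
\end{equation}

\emph{Varying the level.} For small $\delta>0$, let $\chi_\delta$ be the function that vanishes to the left of $t-\delta$ and has derivative
\[
\chi_\delta'(x)=\frac{(\delta-|x-t|)_+}{\delta^2}=\frac{(x-t-\delta)_++(x-t+\delta)_+-2(x-t)_+}{\delta^2}.
\]
It increases from $0$ to $1$ on $[t-\delta,t+\delta]$. Since $H_F\le H_k+e$ with equality at $t$,
\[
\int_G\chi_\delta'(F)\,d\mu=\frac{H_F(t+\delta)+H_F(t-\delta)-2H_F(t)}{\delta^2}\le\frac{H_k(t+\delta)+H_k(t-\delta)-2H_k(t)}{\delta^2},
\]
and the right-hand side tends to $\rho_k(t)$ as $\delta\to0$. We apply Lemma \ref{lem:parts} to $\chi_\delta$ and let $\delta\to0$. The functions $\chi_\delta(F)$ converge boundedly to $1_A$ almost everywhere, and $1-F^2\le 1-t^2+2\delta$ wherever $\chi_\delta'(F)\neq0$. Using \eqref{eq:lower} and the first item of Lemma \ref{lem:sphere}, we get
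\[
N(v)(M+e)\le(1-t^2)\rho_k(t)=kM .
\]
This proves the assertions about $N(v)$. Those about $N(u)$ follow by symmetry, since $g\mapsto\inner{v}{gu}=F(g^{-1})$ has the same distribution as $F$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
As $k\ge1$, the representation has no non-zero invariant vectors. If it is finite-dimensional, then $N(v)\ge k$ for all unit vectors $v$, so Proposition \ref{prop:key} rules out $e_k(V)>0$. Thus $F\preceq\xi_k$ for every matrix coefficient $F$. In general, the Peter--Weyl theorem lets us approximate $u$ and $v$ by unit vectors in a finite-dimensional subrepresentation. This subrepresentation inherits the hypothesis, and the matrix coefficients converge uniformly.
\end{proof}

\section{Deducing the applications}\label{sec:apps}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
The bounds on $\lambda(A)$ follow from Fact \ref{fact:pw}, Theorem \ref{thm:main} and Lemma \ref{lem:sphere}. For the last assertion, apply the Cauchy--Schwarz inequality to
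\[
\Pr[ab\in C]-\gamma=\beta^{-1}\inner{T_A(1_C-\gamma)}{1_B-\beta}.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:tail} and \ref{cor:spectrum}]
By Lemma \ref{lem:sphere}, if $F\preceq\xi_k$ and the average of $F$ over a set of measure $\alpha$ is at least $s>0$, then $\alpha\le(1-s^2)^{k/2}$. For Corollary \ref{cor:tail}, take $k=m$ and the set $\{F\ge t\}$. For Corollary \ref{cor:spectrum}, take $s=\eta$ and let $k$ be the least dimension of a non-zero orbit in $V$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:young}]
If $\|f\|_2=\|h\|_2=1$, then $f*h(x)=\int f(y)h(y^{-1}x)\,d\mu(y)$ is a matrix coefficient of the left regular representation on the mean-zero functions, the two vectors being $f$ and $y\mapsto h(y^{-1})$. We apply Theorem \ref{thm:main} with $\Phi(x)=|x|^p$. On $\SO(n)$ with $n\ne4$, the choice $f(g)=h(g)=\sqrt n\,g_{11}$ gives $f*h(g)=g_{11}$, and equality holds. On $\SO(4)$, where $m=2$, we pull this example back from $\SO(3)$.
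\end{proof}

We also verify that $m=m(G)$ cannot be increased. Let $H$ be a closed subgroup of codimension $m$, and let $v\in L^2(G/H)$ be a smooth $H$-invariant function of mean zero and norm one. Then $\inner{v}{gv}\ge1-C\operatorname{dist}(g,H)^2$, so $\mu(\inner{v}{gv}\ge1-\delta)\ge c\delta^{m/2}$ for small $\delta$. If this coefficient were dominated by $\xi_k$, the same measure would be at most $(2\delta)^{k/2}$. Hence $k\le m$.

\section{The extremal sets in $\SO(n)$}

We begin with a general criterion for the case of equality.

\begin{lemma}\label{lem:equality}
Let $k\ge1$, and let $V$ be an irreducible representation in which every non-zero orbit has dimension at least $k$. Suppose that $F(g)=\inner{u}{gv}$ has average $\lambda_k(\alpha)$ over a set $A$ of measure $\alpha\in(0,1)$. Then $N(v)=k$, and $A$ differs from $\{F>t_k(\alpha)\}$ by a null set. If in addition $\Omega(v)$ is a multiple of $v$, then $\dim V=k+1$.
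\end{lemma}
\begin{proof}
By Theorem \ref{thm:main} we have $e_k(V)=0$. Both inequalities in \eqref{eq:bathtub} are equalities, so the excess is attained by $F$ at $t=t_k(\alpha)$. Proposition \ref{prop:key} gives $N(v)=k$ and $\mu(F=t)=0$, and equality in the first step of \eqref{eq:bathtub} now identifies $A$.

Suppose that $\Omega(v)$ is a multiple of $v$, so that $\Omega(v)=-kv$ by \eqref{eq:omega}. Lemma \ref{lem:parts} then reads $k\int F\chi(F)\,d\mu\le\int\chi'(F)(1-F^2)\,d\mu$. The measure $H_F''$ is the law of $F$, and $H_F(s)-sH_F'(s)=\int_{F>s}F\,d\mu$ for almost all $s$. Therefore
\[
(1-s^2)H_F''\ge k\,(H_F-sH_F')
\]
as measures on $(-1,1)$. By Lemma \ref{lem:sphere}, the function $H_k$ satisfies the same relation with equality. Put $\psi=H_k-H_F\ge0$ and $\omega(s)=(1-s^2)^{-k/2}$. Subtracting the two relations gives
\[
(\omega\psi')'\le\frac{k\,\omega\,\psi}{1-s^2}.
\]
By Proposition \ref{prop:key} we have $\psi(t)=\psi'(t)=0$. Integrating twice from $t$, we find that on every compact subinterval of $(-1,1)$ containing $t$ there is a constant $C$ with $\psi(s)\le C\,|\int_t^s\psi|$. Gr\"onwall's inequality shows that $\psi=0$. So $F$ has the same law as $\xi_k$, and Fact \ref{fact:pw} gives $1/\dim V=\E\,\xi_k^2=1/(k+1)$.
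\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:so}]
The inequality follows from Corollary \ref{cor:gap} and Fact \ref{fact:subgroups}. A cap attains it, because every matrix coefficient of the standard representation has the law of $\xi_{n-1}$.

Conversely, suppose that $\lambda(A)=\lambda_{n-1}(\alpha)$, and choose an irreducible $V$ and a coefficient $F(g)=\inner{u}{gv}$ attaining the maximum in Fact \ref{fact:pw}. By Lemma \ref{lem:equality}, $\dim\mathfrak p=n-1$, and hence $\dim\mathfrak h=\dim\mathfrak{so}(n-1)$. The kernel of the action of $\mathfrak h$ on $\mathfrak p$ is a proper ideal of the simple Lie algebra $\mathfrak{so}(n)$, so it is zero. Thus $\mathfrak h$ acts on $\mathfrak p$ as the whole of $\mathfrak{so}(\mathfrak p)$. The invariant quadratic form $X\mapsto\|Xv\|^2$ on $\mathfrak p$ is therefore proportional to the restriction of our inner product on $\mathfrak g$. Since $\mathfrak h$ annihilates $v$, it follows that $\Omega(v)$ is proportional to the image of $v$ under the Casimir operator, which is a scalar on $V$.

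Lemma \ref{lem:equality} now gives $\dim V=n$. The only irreducible real representation of $\SO(n)$ of this dimension is the standard one, so $\{F>t_{n-1}(\alpha)\}$ is a cap.
\end{proof}

\section{The extremal sets in $\SU(n)$}

The sphere $S^{2n-1}$ is not the smallest homogeneous space of $\SU(n)$, since complex projective space has one dimension fewer. We must therefore deal separately with the representations that live on the latter. Throughout this section $n\ge6$, and $K\subset K^+$ are the subgroups in Fact \ref{fact:subgroups}, with $K$ the stabiliser of $e_1$.

We recall the decomposition of $L^2(S^{2n-1};\CC)$ into the spaces $\mathcal H(p,q)$ of harmonic polynomials of bidegree $(p,q)$; see \cite[Chapter 12]{rudin}. These are irreducible and pairwise inequivalent under $\SU(n)$, and they have dimension at least $n(n+1)/2$ when $p+q\ge2$. By Frobenius reciprocity, they are the only complex irreducible representations with non-zero $K$-fixed vectors, and in each of them these vectors form a complex line. This line is fixed pointwise by $K^+$ if and only if $p=q$.

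\subsection{Zonal functions on projective space}

For $\ell\ge1$, let $V_\ell$ be the space of real-valued functions in $\mathcal H(\ell,\ell)$. These are the nontrivial irreducible real representations with a non-zero $K^+$-fixed vector. Let $v_\ell\in V_\ell$ be a $K$-fixed unit vector, which is unique up to sign, and put $\phi_\ell(g)=\inner{v_\ell}{gv_\ell}$. Write $y(g)=1-|g_{11}|^2$, so that $\mu(y\le r)=r^{n-1}$ for $0\le r\le 1$.

\begin{lemma}\label{lem:zonal}
For every $\ell\ge1$, the average of $|\phi_\ell|$ over a set of measure $a>0$ is at most $1-(1-2/n)\,a^{1/(n-1)}$.
\end{lemma}
\begin{proof}
As a function of $z=ge_1$, the coefficient $\phi_\ell$ is the unique $K$-fixed element of $\mathcal H(\ell,\ell)$ that takes the value $1$ at $e_1$. It is therefore the $K$-average of the harmonic polynomial $(z_1+z_2)^\ell(\bar z_1-\bar z_2)^\ell$. On the sphere, this polynomial has modulus $|z_1^2-z_2^2|^\ell\le|z_1|^2+|z_2|^2$. Averaging over $K$ gives
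\[
|\phi_\ell|\le 1-y+\frac{y}{n-1}=1-\frac{n-2}{n-1}\,y .
\]
The average of $y$ over a set of measure $a$ is at least its average over $\{y\le a^{1/(n-1)}\}$, which is $\frac{n-1}{n}a^{1/(n-1)}$.
\end{proof}

We compare this bound with the one for a sphere of dimension slightly greater than $2n-1$. The calculation is deferred to the Appendix.

\begin{lemma}\label{lem:calc}
Fix $\delta\in(0,1)$ and let $k=2n-1+\delta$. If $n$ is sufficiently large and $2^{-2(1-\delta)n^2}\le a\le1/2$, then $1-(1-2/n)\,a^{1/(n-1)}\le\lambda_k(a)$.
\end{lemma}

Proposition \ref{prop:key} transfers the comparison from the zonal function to all the coefficients of $V_\ell$.

\begin{lemma}\label{lem:excess}
With $\delta$, $k$ and $n$ as in Lemma \ref{lem:calc}, we have $e_k(V_\ell)\le 2^{-2(1-\delta)n^2}$ for all $\ell\ge1$.
\end{lemma}
\begin{proof}
Write $a_0=2^{-2(1-\delta)n^2}$. We may assume that the excess is positive, and that it is attained by $F(g)=\inner{u}{gv}$ at $t$. By Proposition \ref{prop:key}, the integers $N(u)$ and $N(v)$ are at most $2n-1$. By Fact \ref{fact:subgroups}, each of $u$ and $v$ is fixed by a conjugate of $K$, so each is a translate of $\pm v_\ell$. Hence $F$ has the law of $\pm\phi_\ell$.

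Let $A=\{F>t\}$. By Proposition \ref{prop:key} again, $\mu(A)=\Pr[\xi_k>t]$, and so
\[
e_k(V_\ell)=\int_AF\,d\mu-\E[\xi_k1_{\xi_k>t}].
\]
Let $a\le 1/2$ be the smaller of $\mu(A)$ and $1-\mu(A)$. As $\xi_k$ is symmetric, the second term is $a\lambda_k(a)$. As $F$ has mean zero, the first is at most the integral of $|F|$ over a set of measure $a$. If $a\ge a_0$, then Lemmas \ref{lem:zonal} and \ref{lem:calc} make the difference non-positive. Otherwise it is at most $a<a_0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:su}}

Put $j=2n-1$. Caps satisfy $\lambda(A)\ge\lambda_j(\alpha)$, because $\operatorname{Re}g_{11}$ has the law of $\xi_j$. Let $A$ be any set of measure $\alpha\in[2^{-(2-\eps)n^2},1/2]$, and let $F(g)=\inner{u}{gv}$ be a matrix coefficient of a nontrivial irreducible representation $V$. By Fact \ref{fact:pw}, we must show that the average of $F$ over $A$ is at most $\lambda_j(\alpha)$, and that equality forces $A$ to be a cap.

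\subsubsection*{Representations without $K^+$-fixed vectors}
In this case every non-zero orbit has dimension at least $j$, so the inequality follows from Theorem \ref{thm:main} and Lemma \ref{lem:sphere}. Suppose that equality holds. By Lemma \ref{lem:equality}, $N(v)=j$, so $v$ is fixed by a conjugate of $K$, and then so is $\Omega(v)$.

If the complexification of $V$ is irreducible, the vectors fixed by this conjugate form the line $\R v$. Otherwise $V$ is a complex irreducible representation, with an invariant complex structure $J$, and they form the plane spanned by $v$ and $Jv$. In the latter case
\[
\inner{\Omega(v)}{Jv}=-\sum_i\inner{X_iv}{JX_iv}=0 .
\]
So $\Omega(v)$ is a multiple of $v$ in both cases, and Lemma \ref{lem:equality} gives $\dim V=2n$. The complexification of $V$ contains some $\mathcal H(p,q)$, and by dimension $p+q=1$. Thus $V$ is $\CC^n$, and $A$ differs from a cap by a null set.

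\subsubsection*{The representations $V_\ell$}
We show that here the inequality is strict. Take $\delta=\eps/4$ and $k=j+\delta$, and let $t=t_j(\alpha)\ge0$. By Lemma \ref{lem:excess},
\begin{equation}\label{eq:almost}
H_F(t)\le H_k(t)+2^{-(2-\eps/2)n^2}\le H_k(t)+2^{-\eps n^2/2}\alpha .
\end{equation}

The variable $\xi_j^2$ has the Beta distribution with parameters $(1/2,j/2)$. By the product rule for Beta variables, $\xi_k$ has the law of $R\,\xi_j$, where $R\in[0,1]$ is independent of $\xi_j$ and $R^2$ is Beta with parameters $((j+1)/2,\delta/2)$. Since $(Rx-t)_+\le R(x-t)_+$ and $1-R\ge(1-R^2)/2$, we obtain
\[
H_j(t)-H_k(t)\ge(1-\E R)\,H_j(t)\ge\frac{\delta}{2(k+1)}\,H_j(t).
\]
The density $\rho_j$ decreases on $[0,1]$, so $H_j(t)=\int_t^1\Pr[\xi_j>s]\,ds\ge\alpha^2/(2\rho_j(t))$. As $0\le t\le\lambda_j(\alpha)$, Lemma \ref{lem:sphere} gives $\rho_j(t)\le j\alpha/(1-t^2)\le j\alpha^{1-2/j}$. Therefore
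\[
H_j(t)-H_k(t)\ge\frac{\delta\,\alpha^{1+2/j}}{4j(k+1)}\ge2^{-O_\eps(n)}\alpha .
\]
For large $n$ this exceeds the error term in \eqref{eq:almost}. Hence
\[
\int_AF\,d\mu\le H_F(t)+t\alpha<H_j(t)+t\alpha=\alpha\lambda_j(\alpha).
\]

\subsubsection*{Sets of very small measure}
Finally, let $\alpha\le2^{-2n^2}$ and take $A=\{y\le\alpha^{1/(n-1)}\}$, a set of measure $\alpha$. The coefficient $\phi_1=1-\frac{n}{n-1}y$ has average $1-\alpha^{1/(n-1)}$ over $A$. On the other hand, $\lambda_j(\alpha)\le1-\frac12\alpha^{2/j}$ by Lemma \ref{lem:sphere}. Since
\[
\alpha^{\frac1{n-1}-\frac2j}=\alpha^{\frac{1}{(n-1)(2n-1)}}<\frac12,
\]
we conclude that $\lambda(A)>\lambda_j(\alpha)$. This completes the proof of Theorem \ref{thm:su}.\hfill$\square$

\appendix
\section{Comparing projective and spherical caps}

\begin{proof}[Proof of Lemma \ref{lem:calc}]
Write $L=\log(1/a)$, $t=t_k(a)\ge0$ and $b=(1-2/n)\,a^{1/(n-1)}$. We must show that $1-\lambda_k(a)\le b$. We use the estimate
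\[
\rho_k(0)=\frac{\Gamma((k+1)/2)}{\sqrt\pi\,\Gamma(k/2)}=(1+o(1))\sqrt{\frac{k}{2\pi}} .
\]

Suppose first that $L\le n^{1/4}$. Then $1-b\le(L+2)/(n-1)=O(n^{-3/4})$, whereas $\lambda_k(a)\ge\lambda_k(1/2)=2\rho_k(0)/k$, which has order $n^{-1/2}$. This settles the case.

Now let $L\ge n^{1/4}$, and put $z=(ka)^{2/k}$. By Lemma \ref{lem:sphere},
\[
a\ge\E[\xi_k1_{\xi_k>t}]=\frac{\rho_k(0)}{k}(1-t^2)^{k/2}\ge\frac1k(1-t^2)^{k/2},
\]
so $1-t^2\le z$. Hence $1-\lambda_k(a)\le1-t\le z/(1+t)$, and it is enough to prove that $\log(z/b)\le\log(1+t)$. We have
\[
\log\frac zb=\frac{(1+\delta)L}{(n-1)k}+O\Bigl(\frac{\log n}{n}\Bigr),\qquad t^2\ge1-\exp\Bigl(-\frac{2(L-\log k)}{k}\Bigr).
\]
If $n^{1/4}\le L\le n^{5/4}$, then $\log(z/b)=O(n^{-3/4})$, while $t\ge cn^{-3/8}$ for an absolute constant $c>0$. If $n^{5/4}\le L\le2(1-\delta)n^2\log2$, then $\log(z/b)\le(1-\delta^2)\log2+o(1)$, while $t=1-o(1)$. In both ranges the required inequality holds for large $n$.
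\end{proof}

\end{document}
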